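\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\title{$\ZZ^n$-Graded Lie Algebras of Compact Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the graded-simple $\ZZ^n$-graded Lie algebras which have finite-dimensional components and a positive definite invariant Hermitian form. No restriction on growth is imposed. The list consists of the multiloop algebras, $\fsl_N$ over quantum tori, the sin algebras, their hyperbolic analogues, and the Poisson algebras of tori. The main case is that of a vanishing component of degree zero, where there are no real roots. We show that in this case the algebra is automatically generated by fields whose operator product expansions have finitely many poles, and we recover it from these poles.
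\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Golenishcheva-Kutuzova and Kac \cite{GK} introduced $\Gamma$-conformal algebras in order to study fields whose operator product expansion has simple poles at shifted points. In modes, such an expansion is a finite sum
\begin{equation}\label{eq:ope}
 [u_m,v_n]=\sum_{\xi\in\Gamma}\xi^m\,w^\xi_{m+n},\qquad \Gamma\subset\CC^\times .
\end{equation}
Their two basic examples are the twisted affine algebras and the sin algebra of \cite{FFZ}. The place of the first example among all Lie algebras is explained by the classification of simple $\ZZ$-graded Lie algebras of finite growth, conjectured by Kac and proved by Mathieu \cite{M}. The sin algebra is graded by $\ZZ^2$, and the classification of simple $\ZZ^n$-graded Lie algebras for $n\ge2$ is a long-standing problem (see \cite{IM}).

We solve this problem for the algebras that have a compact real form. We assume neither locality nor a bound on the growth. Locality is derived in the course of the proof.

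\begin{definition}
Let $\Lambda\cong\ZZ^n$. A complex Lie algebra $L=\bigoplus_{a\in\Lambda}L_a$ with all $\dim L_a<\infty$ is of \emph{compact type} if it has a symmetric invariant bilinear form, with $(L_a|L_b)=0$ for $a+b\ne0$, and an antilinear involution $*$, such that
\[
 L_a^*=L_{-a},\qquad [x,y]^*=[y^*,x^*],
\]
and $\ip xy=(x|y^*)$ is a positive definite Hermitian form.
\end{definition}

Thus $L$ is the complexification of a real Lie algebra with an invariant inner product, on which a torus acts with finite multiplicities. The operator $\ad x^*$ is adjoint to $\ad x$. Hence $L$ is the orthogonal direct sum of its centre and of graded-simple ideals, and it suffices to classify the latter.

\begin{example}
Let $\theta$ be a real alternating bilinear form on $\Lambda$, and let $s(t)$ be one of the functions $\sin t$, $\sinh t$, $t$. Suppose that $s\circ\theta\ne0$. Denote by $\fs(s,\theta)$ the Lie algebra with basis $e_a$, where $a\in\Lambda$ and $s(\theta(a,\cdot))\ne0$, and with bracket
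\begin{equation}\label{eq:model}
 [e_a,e_b]=s(\theta(a,b))\,e_{a+b}.
\end{equation}
It is graded-simple. It is of compact type, with $e_a^*=-e_{-a}$ and $(e_a|e_b)=-\delta_{a+b,0}$. For $s=\sin$ and $s=\sinh$ it is the derived algebra of a quantum torus. These cases include the sin algebra and its vector generalization \cite[Examples 3.2 and 4.1]{GK}, with parameters of modulus one and positive parameters respectively. For $s(t)=t$ it is the derived Poisson algebra of a torus.
\end{example}

Recall that a \emph{multiloop algebra} is the algebra of fixed points in $\mathfrak g\otimes\CC[t_1^{\pm1},\dots,t_r^{\pm1}]$ defined by $r\ge0$ commuting automorphisms of finite order of a finite-dimensional simple Lie algebra $\mathfrak g$. A \emph{quantum torus} $\CC_q$ is a twisted group algebra of a lattice; its basis elements satisfy $X_aX_b=q(a,b)X_bX_a$. Our main result is the following.

\begin{theorem}\label{th:main}
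Let $L$ be a graded-simple Lie algebra of compact type whose support generates $\Lambda$, and let $L_0=0$. Then either $L$ is a multiloop algebra, or $L$ is isomorphic to some $\fs(s,\theta)$ as a graded Lie algebra.
\end{theorem}

The case $L_0\ne0$ reduces to the known classification of Lie tori. Together they give the complete list.

\begin{theorem}\label{th:all}
A graded-simple Lie algebra of compact type is isomorphic to one of the following:
\begin{enumerate}
\item[(i)] a multiloop algebra;
\item[(ii)] $\fsl_N(\CC_q)$, where $N\ge2$ and all $|q(a,b)|=1$;
\item[(iii)] $\fs(s,\theta)$.
\end{enumerate}
Conversely, each of these is a graded-simple Lie algebra of compact type. An infinite-dimensional simple Lie algebra of compact type belongs to {\rm(ii)} or {\rm(iii)}.
\end{theorem}

Two earlier classifications are closest to ours, and both need a component of degree zero that acts non-trivially. Iohara and Mathieu \cite{IM} classified the simple graded Lie algebras with $\dim L_a=1$ for \emph{all} $a\in\Lambda$. The algebras \eqref{eq:model} have $L_0=0$ and are outside their class. The theory of extended affine Lie algebras and Lie tori \cite{HT,N,ABFP2} starts from the $\fsl_2$-triples of real roots, and when $L_0=0$ there are none. Uniqueness results for the sin bracket, such as \cite{F}, start from an ansatz for the structure constants. Finite-dimensional algebras with $L_0=0$ and one-dimensional components are studied in \cite{HLL}. Theorem~\ref{th:main} is a Lie analogue of the description of ergodic actions of tori on operator algebras \cite{OPT}. Positivity is used throughout our proof, and the classification without it remains open.

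The proof goes as follows. Each line through the origin of $\Lambda$ carries an abelian subalgebra $\fh$, whose roots in $L$ come in circles. One circle and its adjoint generate a Lie algebra with a continuum of roots in the sense of Saveliev and Vershik \cite{SV}. A cubic Serre relation, familiar from the elliptic Hall algebra \cite{S}, holds automatically, and it leaves only three possibilities for the Cartan kernel (\S\ref{sec:1}). In \S\ref{sec:2} we prove that any two root fields are local, possibly with multiple poles. Unbounded kernels are treated in \S\ref{sec:3}. Bounded kernels lead to \eqref{eq:ope} and to a root system on which a group $\Gamma$ acts (\S\ref{sec:4}). A finite $\Gamma$ produces a loop algebra, and an infinite $\Gamma$ forces the root system of $\fsl_\infty$. The theorems are proved in \S\ref{sec:5} and \S\ref{sec:6}.

We shall twice use the following standard fact.
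\begin{itemize}
\item[$(\star)$] Let $e,f,h$ be an $\fsl_2$-triple of operators on a pre-Hilbert space, with $f$ adjoint to $e$. If the space is a direct sum of finite-dimensional eigenspaces of $h$, then it is a sum of finite-dimensional $\fsl_2$-modules.
\end{itemize}

\section{Circles of roots}\label{sec:1}

In \S\S\ref{sec:1}--\ref{sec:5} the algebra $L$ satisfies the hypotheses of Theorem~\ref{th:main}. In particular its centre is zero.

\begin{lemma}\label{lem:normal}
{\rm(a)} If $x$ is homogeneous, then $\|[x,y]\|=\|[x^*,y]\|$ for all $y\in L$.

{\rm(b)} For each $a\in\Lambda$ the subalgebra $\bigoplus_kL_{ka}$ is abelian.
\end{lemma}

\begin{proof}
Since $[x,x^*]\in L_0=0$, the operator $\ad x$ commutes with its adjoint. This gives (a).

For (b), take $x\in L_{ka}$ and $y\in L_{la}$ with $[x,y]\ne0$ and $|k|+|l|$ minimal. By (a) we may assume that $0<k\le l$. Then $y'=[x^*,y]$ is non-zero and has degree $(l-k)a$. Also $\ip{[x,y']}{y}=\|y'\|^2\ne0$, which contradicts minimality.
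\end{proof}

Call a primitive $a\in\Lambda$ a \emph{direction} if $\fh=\bigoplus_k\fh_k$, where $\fh_k=L_{ka}$, is non-zero. We fix a direction until \S\ref{sec:5}. The word \emph{coset} refers to a coset of $\ZZ a$, or to the corresponding part of $L$.

Each coset is an orthogonal direct sum of irreducible graded $\fh$-modules. We call the non-trivial summands \emph{circles}. Thus $L=C\oplus L^1$, where $C$ is the centralizer of $\fh$ and $L^1$ is the sum of the circles. Since $L^1+[L^1,L^1]$ is a non-zero graded ideal,
\begin{equation}\label{eq:span}
 L=L^1+[L^1,L^1].
\end{equation}

By Schur's lemma, $U(\fh)$ acts on a circle through a Laurent polynomial ring in one homogeneous unitary operator. So the circle has an orthonormal basis $u_m\in L_{b+ma}$, $m\in d\ZZ$, such that
\begin{equation}\label{eq:field}
 [x,u_m]=\alpha(x)u_{m+k}\qquad(x\in\fh_k).
\end{equation}
Here $\alpha$ is a linear function on $\fh$, and $\alpha(x^*)=\overline{\alpha(x)}$. Write $\alpha_k$ for its restriction to $\fh_k$. The integers $k$ with $\alpha_k\ne0$ generate $d\ZZ$.

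\begin{definition}
The sequence $u=(u_m)$ is a \emph{field}, $\alpha$ is its \emph{root}, and $d\geq 1$ is its \emph{period}. The set of all roots is denoted by $\Delta$. For $\xi\in\CC^\times$ define $\alpha^\xi$ by $(\alpha^\xi)_k=\xi^k\alpha_k$. If $|\xi|=1$, we call $\alpha^\xi$ a \emph{rotation} of $\alpha$.
\end{definition}

The roots of the fields in a given circle are the rotations of any one of them, and $\alpha^\xi=\alpha$ if and only if $\xi^d=1$. The sequence $\bar u_m=u_{-m}^*$ is a field with root $-\alpha$.

Define $x^\alpha_k\in\fh_k$ by $\alpha(x)=\ip x{x^\alpha_k}$ for $x\in\fh_k$. Invariance of the form gives
\begin{equation}\label{eq:coroot}
 [u_m,\bar u_n]=x^\alpha_{m+n}.
\end{equation}
The role of the Cartan matrix is played by
\[
 \kappa_{\alpha\beta}(k)=\beta(x^\alpha_k)=\ip{\beta_k}{\alpha_k},\qquad
 \lambda_\alpha(k)=\kappa_{\alpha\alpha}(k)=\|\alpha_k\|^2 .
\]
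The function $\lambda_\alpha$ is even, and $\lambda_\alpha(0)=0$. We say that $\alpha$ and $\beta$ are \emph{disjoint} if $\kappa_{\alpha\beta}=0$ identically.

\begin{lemma}\label{lem:disjoint}
{\rm(a)} Commuting circles have disjoint roots.

{\rm(b)} Distinct circles in one coset have disjoint roots.
\end{lemma}

\begin{proof}
If $[M,N]=0$, then $[M^*,N]=0$ by Lemma~\ref{lem:normal}(a). Now (a) follows from \eqref{eq:coroot}.

In (b) we have $[M,N^*]\subset\fh$. For $y\in M$, $z\in N$ and $x\in\fh$ we have $\ip{[y,z^*]}{x}=\ip y{[x,z]}=0$. Hence $[M,N^*]=0$. So $[M,N]=0$, and (a) applies.
\end{proof}

In particular the decomposition into circles is unique. For homogeneous $z\in C$ and a field $u$, the sequence $[z,u_m]$ is a scalar multiple of a field with the same root.

\begin{proposition}\label{prop:types}
Let $\alpha$ be a root of period $d$. For some $K>0$, the function $j\mapsto\lambda_\alpha(jd)$ is one of
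\[
 K\sin^2j\varphi\quad(0<\varphi\le\pi/2),\qquad Kj^2,\qquad K\sinh^2j\varphi\quad(\varphi>0).
\]
\end{proposition}

We call $\alpha$ \emph{elliptic}, \emph{parabolic} or \emph{hyperbolic} accordingly.

\begin{proof}
Measure all indices in units of $d$, and write $\lambda_j=\lambda_\alpha(jd)$. By \eqref{eq:field} and \eqref{eq:coroot},
\begin{equation}\label{eq:triple}
 [u_p^*,[u_m,u_n]]=(\lambda_{n-p}-\lambda_{m-p})\,u_{m+n-p}.
\end{equation}
If $\lambda_1=0$, then $[u_1,u_0^*]=0$, so $[u_1,u_0]=0$. Then \eqref{eq:triple} makes $\lambda$ constant, which is impossible. Thus $\lambda_1>0$.

The elements $u_0$ and $[u_1,u_{-1}]$ have degrees $b$ and $2b$. By Lemma~\ref{lem:normal}(b),
\[
 [u_0,[u_1,u_{-1}]]=0 .
\]
Applying $\ad u_{-1}^*$ gives $\lambda_1[u_2,u_{-1}]=(\lambda_2-\lambda_1)[u_1,u_0]$. Applying $\ad u_p^*$ to this gives
\[
 \lambda_1(\lambda_{p+1}-\lambda_{p-2})=(\lambda_2-\lambda_1)(\lambda_p-\lambda_{p-1}).
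\]
This recursion determines $\lambda$ from $\lambda_0=0$, $\lambda_{\pm1}$ and $\lambda_2$. The three listed functions satisfy it. They have $\lambda_2/\lambda_1$ equal to $4\cos^2\varphi$, $4$ and $4\cosh^2\varphi$, which covers all non-negative values.
\end{proof}

\section{Locality of root fields}\label{sec:2}

Consider the $L$-module $\hat L=\prod_cL_c$. We identify a field $v$ with root $\beta$ with the vector $\sum_nv_n\in\hat L$, so that $x\cdot v=\beta(x)v$ for $x\in\fh$.

By Lemma~\ref{lem:disjoint}(b), a generalized eigenvector of $\fh$ supported on one coset is of one of two kinds. Either it lies in the completion of $C$ and has eigenvalue $0$. Or it is $\sum_sf(s)\eta^{-s}w_s$, where $f$ is a polynomial and $w$ is a field with some root $\gamma$; then its eigenvalue is $\gamma^\eta$.

\begin{proposition}\label{prop:local}
Let $u,v$ be fields with roots $\alpha,\beta$, and let $d$ be the period of $\alpha$.

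{\rm(a)} There is a finite expansion
\[
 u_m\cdot v=\sum_\xi\xi^mP_\xi(m)\qquad(m\in d\ZZ),
\]
where the numbers $\xi^d$ are distinct and the $P_\xi$ are non-zero polynomials with values in $\hat L$. The coefficients of $P_\xi$ are generalized eigenvectors with eigenvalue $\alpha^\xi+\beta$. We call the numbers $\xi$ the \emph{poles} of $(u,v)$, and call $\xi$ \emph{simple} if $P_\xi$ is constant.

{\rm(b)} If $\xi$ is a pole and $|\xi|=1$, then $\alpha^\xi+\beta\in\Delta\cup\{0\}$. If some pole has $|\xi|\ne1$, then $\alpha$ and $\beta$ are hyperbolic, with the same $d$ and $K$, and
\[
 \beta_{jd}=\pm\zeta^j\,\frac{\sinh j\varphi_\beta}{\sinh j\varphi_\alpha}\,\alpha_{jd}\qquad(j\ne0)
\]
for a fixed sign and some $\zeta$ with $|\zeta|=1$.

{\rm(c)} If $\xi$ is a multiple pole and $|\xi|=1$, then $\beta=\tau\alpha^\xi$ with $\tau$ real and $\tau\ne0,-1$. The contribution of $\xi$ to $[u_m,v_n]$ is
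\[
 \xi^m\bigl(c\,(\tau m-n)+c'\bigr)w_{m+n},
\]
where $c\ne0$ and $w$ is a field with root $\alpha^\xi+\beta$.

{\rm(d)} The function $\kappa_{\alpha\beta}$ is an exponential polynomial. If all poles of $(u,v)$ and $(\bar u,v)$ have modulus one, it has at most polynomial growth. If they are moreover simple, it has at most linear growth.
\end{proposition}

\begin{proof}
(a) Let $M$ be the circle of $u$. For $x\in\fh_k$ we have
\begin{equation}\label{eq:equiv}
 x\cdot(u_m\cdot v)=\alpha(x)\,u_{m+k}\cdot v+\beta(x)\,u_m\cdot v .
\end{equation}
So $M\cdot v$ is a quotient of the module $\CC[z^{\pm1}]$ on which $x$ acts by $\alpha(x)z^{k/d}+\beta(x)$, and $u_m\cdot v$ is the image of $z^{m/d}$. It suffices to show that $M\cdot v$ is finite-dimensional.

Choose $x\in\fh_d$ with $\alpha(x)\ne0$. A circle not killed by $x$ has period dividing $d$, so the relevant coset contains only finitely many such circles. The projection of $M\cdot v$ to the rest of the coset is killed by $\alpha(x)z+\beta(x)$, and so has dimension at most one.

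On the completion of each of the finitely many circles, the elements of degree zero of $U(\fh)$ act by scalars. So it is enough to find such an element that acts on $\CC[z^{\pm1}]$ by a non-constant Laurent polynomial. Choose $y\in\fh_{d'}$ with $d'>0$ and $\beta(y)\ne0$. If $\beta(x)\ne0$, take $xx^*$. If $\alpha(y)\ne0$, take $yy^*$. Otherwise take $x^{d'}(y^*)^d$.

(b) By (a) we have $\xi^k\alpha_k+\beta_k=\eta^k\gamma_k$ for all $k$, with $\gamma\in\Delta\cup\{0\}$. Replacing $x$ by $x^*$ and conjugating gives
\[
 \bar\xi^{-k}\alpha_k+\beta_k=\bar\eta^{-k}\gamma_k .
\]
If $|\xi|=1$, it follows that $\gamma=0$ or $|\eta|=1$, as claimed.

Now let $\xi=\xi_0e^p$, with $|\xi_0|=1$ and $p\ne0$ real. Then $\gamma\ne0$ and $\eta=\eta_0e^r$, with $|\eta_0|=1$ and $r\ne0$ real. Solving the two equations, we get for $k\neq0$
\[
 \beta_k=\xi_0^k\,\frac{\sinh k(p-r)}{\sinh kr}\,\alpha_k,\qquad
 \gamma_k=(\xi_0/\eta_0)^k\,\frac{\sinh kp}{\sinh kr}\,\alpha_k .
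\]
So $p\ne r$, and the three roots have the same period.

An elliptic or parabolic function from Proposition~\ref{prop:types} does not remain on that list when it is multiplied by a factor asymptotic to a growing or decaying exponential. So if $\alpha$ were not hyperbolic, we would have $|p|=|p-r|=|r|$, which is impossible. Hence $\alpha$ is hyperbolic, and $\lambda_\beta(jd)\sim\frac K4e^{cj}$ for some real $c$ as $j\to+\infty$. Therefore $\beta$ is hyperbolic with the same $K$, and the formula follows.

(c) Put $\delta=\alpha^\xi+\beta$. If $\delta=0$, then $\fh$ kills $P_\xi(m)$, and \eqref{eq:equiv} gives $P_\xi(m+d)=P_\xi(m)$. So the pole would be simple.

Thus $\delta$ is the root of a field $w$, and $P_\xi(m)=\sum_np(m,n)w_{m+n}$ with a non-constant polynomial $p$. By \eqref{eq:equiv},
\[
 \bigl(p(m+k,n)-p(m,n)\bigr)(\alpha^\xi)_k+\bigl(p(m,n+k)-p(m,n)\bigr)\beta_k=0 .
\]
The terms of top degree in $(m,n)$ show that $\beta=\tau\alpha^\xi$. The number $\tau$ is real, since both functions are roots, and $\tau\ne0,-1$. Now
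\[
 p(m+k,n)+\tau p(m,n+k)=(1+\tau)p(m,n)
\]
for infinitely many $k$, hence for all $k$. The coefficient of $k$ gives $p=f(\tau m-n)$. The coefficient of $k^2$ gives $(\tau^2+\tau)f''=0$.

(d) By \eqref{eq:coroot},
\begin{equation}\label{eq:jac}
 \kappa_{\alpha\beta}(m+n)\,v=u_m\cdot(\bar u_n\cdot v)-\bar u_n\cdot(u_m\cdot v)\qquad(m,n\in d\ZZ).
\end{equation}
Let $S$ be the shift by $d$. Let $\pi$ be the polynomial of least degree such that $\pi(S)$ kills both sequences $u_m\cdot v$ and $\bar u_m\cdot v$. Applying $\pi(S)$ to \eqref{eq:jac} in each of the two variables gives $\pi(S)^2\kappa_{\alpha\beta}=0$.
\end{proof}

When all poles are simple, part (a) is the expansion \eqref{eq:ope}.

\begin{lemma}\label{lem:conn}
The set $\Delta$ is not the union of two non-empty rotation-invariant subsets such that every root of the first is disjoint from every root of the second.
\end{lemma}

\begin{proof}
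Suppose it is, and let $\alpha,\beta$ lie in different subsets. A relation $\alpha^\xi+\beta=\gamma^\eta$ with $\gamma\in\Delta\cup\{0\}$ is impossible. Indeed, one of $\alpha,\beta$ is disjoint from the other and from $\gamma$, and would have to vanish. So the corresponding fields have no poles, and their circles commute.

The circles of the first subset therefore generate a graded ideal, which must be $L$. The other circles are then central, a contradiction.
\end{proof}

\begin{definition}\label{def:regular}
The direction $a$ is \emph{periodic} if there is a bijective operator on $L$, homogeneous of non-zero degree in $\ZZ a$, that commutes with $\ad L$.

The direction is \emph{regular} if all roots have the same period $d$, and there are linear functions $\varepsilon_j$ on $\fh_{jd}$ ($j\ne0$), with $\|\varepsilon_j\|^2=K>0$ independent of $j$, for which one of the following holds.
\begin{itemize}
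\item[(E)] Every root has the form $\alpha_{jd}=(\xi^j-\eta^j)\varepsilon_j$ with $|\xi|=|\eta|=1$, and infinitely many ratios $\xi/\eta$ occur.
\item[(H)] Every root has the form $\alpha_{jd}=(\xi^j-\eta^j)\varepsilon_j$ with $\xi/\eta>0$ and $|\xi\eta|=1$.
\item[(P)] Every root has the form $\alpha_{jd}=\tau j\,\xi^j\varepsilon_j$ with $\tau$ real and $|\xi|=1$, and $K=1$.
\end{itemize}
\end{definition}

In the next two sections we prove that every direction is periodic or regular.

\section{Parabolic and hyperbolic roots}\label{sec:3}

\begin{proposition}\label{prop:unbounded}
If some root is not elliptic, then $a$ is regular, of type {\rm(H)} or {\rm(P)}.
\end{proposition}

\begin{proof}
Let $\alpha$ be a non-elliptic root. Call $\beta$ \emph{parallel} to $\alpha$ if $\beta_k\in\CC\alpha_k$ for all $k$.

Suppose that a root $\beta$ is not parallel to $\alpha$. By Proposition~\ref{prop:local}(b),(c), all poles between fields with roots $\pm\alpha$ and $\beta$ are simple and of modulus one. So $\kappa_{\alpha\beta}(k)=O(k)$. If $\beta$ is not disjoint from $\alpha$, Lemma~\ref{lem:disjoint}(a) provides a pole $\xi$. Then $\beta'=\alpha^\xi+\beta$ is again a root that is not parallel to $\alpha$. Hence
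\[
 \xi^k\lambda_\alpha(k)=\kappa_{\alpha\beta'}(k)-\kappa_{\alpha\beta}(k)=O(k),
\]
which is false. So every root is parallel to $\alpha$ or disjoint from it. By Lemma~\ref{lem:conn}, all roots are parallel to $\alpha$. In particular $|\kappa_{\alpha\beta}|^2=\lambda_\alpha\lambda_\beta$ for every root $\beta$.

If $\alpha$ is hyperbolic, then $\kappa_{\alpha\beta}$ does not have polynomial growth. So there is a pole off the unit circle, and Proposition~\ref{prop:local}(b) gives (H).

It remains to consider the case where $\alpha$ is parabolic and no root is hyperbolic. Then all poles have modulus one. If $\beta$ is parabolic, $\kappa_{\alpha\beta}$ grows quadratically. So there is a multiple pole, and $\beta$ is a real multiple of a rotation of $\alpha$.

If $\beta$ were elliptic, take a pole $\xi$. The root $\alpha^\xi+\beta$ is parabolic, so $\beta_k=(\tau\zeta^k-\xi^k)\alpha_k$ for some $\tau$ and $\zeta$. Such a function is bounded only if it is zero. This proves (P).
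\end{proof}

\section{Elliptic roots and the group $\Gamma$}\label{sec:4}

In this section all roots are elliptic. Then all poles have modulus one. Each $\kappa_{\alpha\beta}$ is a bounded exponential polynomial, that is, a trigonometric polynomial.

\begin{lemma}\label{lem:simple}
All poles are simple.
\end{lemma}

\begin{proof}
A simple pole with $\alpha^\xi+\beta\ne0$ makes a bounded contribution to $[u_m,v_n]$. A pole with $\alpha^\xi+\beta=0$ contributes only to the component in $C$.

Suppose that $(u,v)$ has a multiple pole $\xi$, and let $\tau$ and $w$ be as in Proposition~\ref{prop:local}(c). If $\tau=1$, then
\[
 \ip{v_n}{[\bar u_{-m},w_{m+n}]}=\ip{[u_m,v_n]}{w_{m+n}}
\]
is unbounded. So $(\bar u,w)$ has a multiple pole, and its roots are $-\alpha$ and $2\alpha^\xi$. Replacing the pair if necessary, we may assume that $|\tau|\ne1$.

Now no rotation of $\pm\alpha$ is opposite to $\beta$, so $\|[\bar u_{-m},v_m]\|=O(m)$. The Jacobi identity gives
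\[
 \ip{[u_m,v_0]}{[u_0,v_m]}=\ip{[\bar u_0,v_0]}{[\bar u_{-m},v_m]}-\kappa_{\alpha\beta}(m)=O(m).
\]
The pair $(u,v)$ has one or two multiple poles $\xi$, with $\tau_\xi=\pm\tau$. The corresponding roots $(1+1/\tau_\xi)\beta$ have different norms, so their circles are orthogonal. By Proposition~\ref{prop:local}(c), the left-hand side equals
\[
 -m^2\sum_\xi|c_\xi|^2\tau_\xi\,\xi^m+O(m),
\]
where the sum is over the multiple poles. This sum is a non-zero trigonometric polynomial on $d\ZZ$, so it does not tend to zero. This is a contradiction.
\end{proof}

On the real span of $\Delta$ define $(\alpha,\beta)$ as the mean value over $k\in\ZZ$ of $\ip{\beta_k}{\alpha_k}$. This is a real inner product, invariant under rotations, and
\begin{equation}\label{eq:fourier}
 \kappa_{\alpha\beta}(k)=\sum_{|\xi|=1}(\alpha^\xi,\beta)\,\xi^k\qquad\text{(a finite sum).}
\end{equation}
Comparing with Proposition~\ref{prop:types}, we find that for $\alpha\in\Delta$
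\begin{equation}\label{eq:signs}
 (\alpha^\xi,\alpha)\le0\ \text{ unless }\alpha^\xi=\alpha,\qquad\text{and}\qquad\sum_{|\xi|=1}(\alpha^\xi,\alpha)=0 .
\end{equation}

\begin{lemma}\label{lem:roots}
The set $\Delta$ is invariant under the reflections in its elements. If $\alpha,\beta\in\Delta$ are not proportional, then $2(\alpha,\beta)/(\alpha,\alpha)\in\ZZ$.
\end{lemma}

\begin{proof}
Since $\Delta=-\Delta$, we may assume that $\alpha$ and $\beta$ are not proportional. Choose fields $u,v$ with these roots, and let $u_0\in L_b$, $v_0\in L_c$. Let $V_j\subset\hat L$ be the space of eigenvectors with eigenvalue $\beta+j\alpha$ that are supported on the coset of $c+jb$. It is zero or spanned by a field. Equip it with the mean value of the inner products of components.

For $y\in V_j$, let $ey\in V_{j+1}$ and $fy\in V_{j-1}$ be the constant terms of the trigonometric polynomials $u_m\cdot y$ and $\bar u_m\cdot y$. Eigenvectors with different eigenvalues are orthogonal in the mean, and $\ad\bar u_0$ is adjoint to $\ad u_0$. Hence $f$ is adjoint to $e$.

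Take a polynomial $\pi$ with $\pi(1)=1$ such that $\pi(S)$ kills all non-constant exponentials in
\[
 u_m\cdot y,\quad \bar u_m\cdot y,\quad u_m\cdot fy,\quad \bar u_m\cdot ey,\quad\kappa_{\alpha\beta}(m),\quad\lambda_\alpha(m).
\]
Apply $\pi(S)$ in both variables to \eqref{eq:jac}, written for $y$. We get
\[
 [e,f]\,y=d\,(\alpha,\beta+j\alpha)\,y .
\]
After rescaling $e$ and $f$ by a positive constant, $(\star)$ applies to $\bigoplus_jV_j$. This gives both assertions.
\end{proof}

Divide $\Delta$ into components, the connected components of the relation of non-orthogonality. By \eqref{eq:fourier} and Lemma~\ref{lem:conn}, the rotations permute the components transitively. Fix a component $\Delta_1$, and let $\Gamma$ be its stabilizer in the unit circle.

\begin{proposition}\label{prop:finite}
If $\Gamma$ is finite, then $a$ is periodic.
\end{proposition}

\begin{proof}
Let $D=|\Gamma|$. All periods divide $D$. Every circle contains a field $u$ with root in $\Delta_1$. Define $T$ on $L^1$ by $Tu_m=u_{m+D}$. This does not depend on the choice of $u$, since two choices differ by a constant, a shift of the index, and a factor $\xi^m$ with $\xi\in\Gamma$. The operator $T$ is symmetric for $(\,|\,)$, and it commutes with $\ad C$.

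Let $u,v$ have roots $\alpha,\beta\in\Delta_1$. Every pole $\xi$ of $(u,v)$ lies in $\Gamma$. Otherwise $\alpha^\xi$ and $\beta$ would lie in different components, while the root $\alpha^\xi+\beta$ would be orthogonal to neither. The poles are simple, so $u_{m+D}\cdot v=u_m\cdot v$. In other words,
\begin{equation}\label{eq:T}
 [Ty_1,y_2]=[y_1,Ty_2]\qquad(y_i\in L^1).
\end{equation}
Put $t=T^2$. By \eqref{eq:T} and invariance, $([ty_1,y_2]|y_3)=([y_1,y_2]|ty_3)$. The Jacobi identity reads
\[
 ([y_1,y_2]|[y_3,y_4])+([y_2,y_3]|[y_1,y_4])+([y_3,y_1]|[y_2,y_4])=0 .
\]
Replace $(y_1,y_2,y_3,y_4)$ by $(Ty_1,Ty_2,T^{-1}y_3,T^{-1}y_4)$. By \eqref{eq:T} the last two terms do not change, so neither does the first. Hence
\[
 ([ty_1,y_2]|[y_3,y_4])=([y_1,y_2]|[ty_3,y_4]).
\]
By \eqref{eq:span} and the non-degeneracy of the form, the rule $t[y_1,y_2]=[ty_1,y_2]$ therefore extends $t$ to a well-defined symmetric operator on $L$.

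Let $y\in L^1$. Then $t[y,z]=[ty,z]$ for $z\in L^1$ and for $z\in C$, hence for all $z\in L$. It follows that
\[
 ([y,tz]|z')=-(z|[ty,z'])=(t[y,z]|z')\qquad(z,z'\in L).
\]
So $t$ commutes with $\ad L^1$, and hence with $\ad L$. It is non-zero of degree $2Da$, and it is bijective because $L$ is graded-simple.
\end{proof}

\begin{proposition}\label{prop:infinite}
If $\Gamma$ is infinite, then $a$ is regular of type {\rm(E)}.
\end{proposition}

\begin{proof}
A root is orthogonal to all but finitely many of its rotations, so $\Delta_1$ has infinite rank. Each root in $\Delta_1$ is therefore non-orthogonal to some root not proportional to it. By Lemma~\ref{lem:roots}, each line contains only finitely many elements of $\Delta_1$.

Let $R$ consist of the shortest elements of $\Delta_1$ on each line. It is invariant under its reflections, and its Cartan numbers are integers. Distinct lines make angles of at least $\pi/6$, so each finite-dimensional subspace contains finitely many elements of $R$. Thus $R$ is a reduced irreducible locally finite root system of infinite rank.

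By the classification of such systems \cite[\S\S8--9]{LN}, $R$ is one of the classical systems $A_I$, $B_I$, $C_I$, $D_I$, written in an orthonormal basis $(\epsilon_i)_{i\in I}$ after scaling the inner product. Its automorphisms are signed permutations of this basis, and in type $A$ they are permutations up to a common sign. So $\Gamma$ acts on the set of vectors $\pm\epsilon_i$. Let $\epsilon$ be one of these vectors.

The stabilizer of $\epsilon$ in $\Gamma$ is finite. Indeed, take a root $\alpha=\epsilon+\epsilon'$. If $\epsilon^\xi=\epsilon$, then either $(\alpha^\xi,\alpha)\ne0$, or $\epsilon'^{\,\xi}=-\epsilon'$ and $\xi^2$ fixes $\alpha$. Each of these happens for finitely many $\xi$.

Next, $-\epsilon$ is not in the orbit of $\epsilon$. Suppose that $\epsilon^\zeta=-\epsilon$. Choose a square $\xi$ in $\Gamma$ such that $\xi^2$ does not preserve $\RR\epsilon$. Then $\alpha=\epsilon-\epsilon^\xi$ is a root, and
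\[
 (\alpha^{\zeta\xi},\alpha)=(\epsilon^{\xi^2}-\epsilon^\xi,\ \epsilon-\epsilon^\xi)=1,\qquad(\alpha,\alpha)=2 .
\]
This contradicts \eqref{eq:signs}.

So, after changing the signs of some $\epsilon_i$, the group $\Gamma$ permutes the basis. For an orbit $O\subset I$ let $d_O$ be the order of the stabilizer of its points. For $\alpha\in R$, formula \eqref{eq:signs} gives
\[
 0=\sum_{\xi\in\Gamma}(\alpha^\xi,\alpha)=\sum_Od_O\Bigl(\sum_{i\in O}(\alpha,\epsilon_i)\Bigr)^2 .
\]
Hence every element of $R$ is a difference of two basis vectors from one orbit. It follows that $R$ has type $A$, and that there is a single orbit. A longer multiple of an element of $R$ would violate Lemma~\ref{lem:roots}. So
\[
 \Delta_1=\{\epsilon^\xi-\epsilon^\eta:\ \xi,\eta\in\Gamma,\ \xi^d\ne\eta^d\},
\]
where $d$ is the order of the stabilizer of $\epsilon$.

For $\alpha=\epsilon^\xi-\epsilon^\eta$ and $\beta=\epsilon^{\xi'}-\epsilon^{\eta'}$, formula \eqref{eq:fourier} shows that $\kappa_{\alpha\beta}(k)=0$ unless $d$ divides $k$. For such $k$ it gives
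\[
 \ip{\beta_k}{\alpha_k}=K\,(\xi'^k-\eta'^k)\,\overline{(\xi^k-\eta^k)},
\]
with a constant $K>0$. For $k=jd\ne0$ this Gram matrix has rank one. Hence $\alpha_{jd}=(\xi^{jd}-\eta^{jd})\varepsilon_j$, with $\varepsilon_j$ independent of $\alpha$ and $\|\varepsilon_j\|^2=K$. All other roots are rotations of these, so (E) holds.
\end{proof}

\section{Recovering the structure constants}\label{sec:5}

For a regular direction put $\sigma(z)=|z+z^{-1}-2|$ in cases (E) and (H), and $\sigma(z)=(\log z)^2$ in case (P).

\begin{lemma}\label{lem:chi}
Let $a$ be regular. Then $\dim L_{ja}=1$ for all $j\ne0$. There is a homomorphism $\chi_a:\Lambda\to\CC^\times$, with infinite image, such that $L_b\cap L^1$ is one-dimensional if $\chi_a(b)\ne1$ and is zero otherwise. Its values have modulus one in case {\rm(E)} and are positive in the other cases. For unit vectors $x\in L_{ja}$ and $y\in L_b\cap L^1$,
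\begin{equation}\label{eq:norm}
 \|[x,y]\|^2=K\sigma(\chi_a(b)^j).
\end{equation}
\end{lemma}

\begin{proof}
No two roots are disjoint, so each coset contains at most one circle. Let $\Sigma$ be the set of degrees that occur in circles. For $b\in\Sigma$, write a root of the corresponding circle as in Definition~\ref{def:regular}. Put $\chi(b)=\xi/\eta$ in cases (E) and (H), and $\chi(b)=e^\tau$ in case (P). Then $\chi(b)\ne1$ and $\chi(-b)=\chi(b)^{-1}$.

We claim that
\begin{equation}\label{eq:mult}
 b,c\in\Sigma,\quad\chi(b)\chi(c)\ne1\quad\Longrightarrow\quad b+c\in\Sigma,\quad\chi(b+c)=\chi(b)\chi(c).
\end{equation}
Indeed, the corresponding fields have a pole, by Lemma~\ref{lem:disjoint}(a). So there is an eigenvector supported on $b+c+d\ZZ a$ whose eigenvalue is a rescaling $\alpha^\xi$ of the first root plus the second root. By linear independence of exponentials in $j$, this eigenvalue is non-zero, and the invariant $\chi$ of its circle is $\chi(b)\chi(c)$. This proves \eqref{eq:mult}. In particular $\chi$ takes infinitely many values in all three cases.

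Let $b=b_1+\dots+b_r$ with $b_i\in\Sigma$. Choose $g\in\Sigma$ such that all the products $\chi(g)\chi(b_1)\cdots\chi(b_i)$ differ from $1$. By \eqref{eq:mult},
\[
 g+b\in\Sigma,\qquad\chi(g+b)=\chi(g)\prod_i\chi(b_i).
\]
Taking $b=0$, we see that $\chi$ extends to a homomorphism $\chi_a$ on the group generated by $\Sigma$. That group is $\Lambda$, by \eqref{eq:span}. If $\chi_a(b)\ne1$, then $b=(g+b)+(-g)\in\Sigma$. Thus $\Sigma=\{b:\chi_a(b)\ne1\}$.

Choose $b$ with $\chi_a(b)\ne1$ and $\chi_a(b+a)\ne1$. The degrees $b$ and $b+a$ occur in the same circle, so $d=1$. As the centre is zero, the roots separate the points of $\fh_j$. Hence $\dim\fh_j=1$ for $j\ne0$, and \eqref{eq:norm} is the formula for $\|\alpha_j\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Propositions~\ref{prop:unbounded}, \ref{prop:finite} and \ref{prop:infinite}, each direction is periodic or regular. Let $Q\subset\Lambda\otimes\RR$ be the span of the periodic directions.

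If $Q$ is the whole space, then the support of the centroid of $L$ has finite index in $\Lambda$. A graded-simple complex algebra with finite-dimensional components and this property is a multiloop algebra, by the realization theorem of \cite{ABFP1}.

Assume now that $Q$ is a proper subspace, and let $\Lambda^\circ=\Lambda\setminus Q$. Let $\Sigma^\circ$ be the set of $a\in\Lambda^\circ$ with $L_a\ne0$. It is non-empty, and it consists of the non-zero multiples of the directions outside $Q$, all of which are regular. For $a\in\Sigma^\circ$ choose a unit vector $e_a\in L_a$. Extend the notation of Lemma~\ref{lem:chi} by $\chi_{ja}=\chi_a^j$, and by $\chi_a=1$ for $a\in\Lambda^\circ\setminus\Sigma^\circ$.

We say that a statement holds for \emph{generic} $x\in\Lambda$ if it holds outside finitely many affine hyperplanes. For $a\in\Sigma^\circ$ we have $\chi_a(x)\ne1$ for generic $x$, since $\chi_a$ has infinite image.

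\smallskip
\emph{Step 1: absolute values.} Let $a,b\in\Sigma^\circ$. By \eqref{eq:norm},
\[
 K_a\sigma_a(\chi_a(b)^j)=\|[e_{ja},e_b]\|^2=\|[e_a,e_{jb}]\|^2=K_b\sigma_b(\chi_b(a)^j)\qquad(j\ne0),
\]
where the subscripts indicate the direction. If $\chi_a(b)\ne1$, this forces $a$ and $b$ to have the same type and the same $K$. Any two elements of $\Sigma^\circ$ can be compared with a generic third one. So the type and $K$ are the same throughout $\Sigma^\circ$, and
\[
 \chi_a(b)=\chi_b(a)^{\pm1}\qquad(a,b\in\Lambda^\circ).
\]
Put $\Phi_a=\chi_a+\chi_a^{-1}$, so that $\Phi_a(b)=\Phi_b(a)$. If $a$, $a'$ and $a\pm a'$ lie in $\Lambda^\circ$, then
\begin{equation}\label{eq:dalembert}
 \Phi_a\Phi_{a'}=\Phi_{a+a'}+\Phi_{a-a'} .
\end{equation}
This holds on $\Lambda^\circ$ by symmetry. It then holds on $\Lambda$, since both sides are sums of characters.

Fix $b_0\in\Sigma^\circ$ and a non-zero homomorphism $\ell:\Lambda\to\ZZ$ that factors through $\chi_{b_0}$. A periodic direction has a non-zero multiple $c$ with $L_c\cong L_0=0$, and then $\chi_{b_0}(c)=1$. So $\ell$ vanishes on $Q\cap\Lambda$, and the semigroup $H=\{a:\ell(a)>0\}$ lies in $\Lambda^\circ$.

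For $a\in H$ let $q_a$ be the unique character among $\chi_a^{\pm1}$ with $q_a(b_0)=\chi_{b_0}(a)$. Let $a,a'\in H$ and $\ell(a)\ne\ell(a')$. By \eqref{eq:dalembert} and linear independence of characters, $q_{a+a'}=q_a^{\pm1}q_{a'}^{\pm1}$. Evaluating at $b_0$ shows that both signs are positive. For arbitrary $a,a'\in H$, take $g$ with $\ell(g)$ large. Then
\[
 q_{a+a'}q_g=q_{a+a'+g}=q_aq_{a'+g}=q_aq_{a'}q_g .
\]
So $a\mapsto q_a$ is a homomorphism on $H$, and it extends to a bimultiplicative function $q(a,b)$ on $\Lambda\times\Lambda$.

Applying \eqref{eq:dalembert} to the pair $a+g$, $g$ shows that $\chi_a=q(a,\cdot)^{\pm1}$ for all $a\in\Lambda^\circ$. In particular $q(a,a)=1$ on $\Lambda^\circ$. Using $g$, $a+g$ and $a+2g$ with $g$ generic, we get $q(a,a)=1$ for all $a\in\Lambda$.

Choose a real alternating form $\theta$ such that $q=e^{2i\theta}$, $e^{2\theta}$ or $e^\theta$ in cases (E), (H), (P) respectively. Let $s(t)$ be $\sin t$, $\sinh t$ or $t$ accordingly, and put $c_0=s\circ\theta$. After rescaling the form on $L$, formula \eqref{eq:norm} becomes
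\[
 \|[e_a,e_b]\|=|c_0(a,b)|\qquad(a,b\in\Sigma^\circ).
\]

\smallskip
\emph{Step 2: phases.} Suppose that $a,b,a+b\in\Lambda^\circ$ and $c_0(a,b)\ne0$. Then these three elements lie in $\Sigma^\circ$, and we define $r(a,b)$ by
\[
 [e_a,e_b]=r(a,b)\,c_0(a,b)\,e_{a+b}.
\]
Thus $|r(a,b)|=1$ and $r(a,b)=r(b,a)$.

For generic $x$, the Jacobi identity for $e_a,e_b,e_x$ has three non-zero terms. They have the same absolute values as the three real terms of the Jacobi identity for $c_0$. By the case of equality in the triangle inequality,
\begin{equation}\label{eq:cocycle}
 r(a,b)\,r(a+b,x)=r(b,x)\,r(a,b+x)=r(a,x)\,r(b,a+x).
\end{equation}

We now use the device of generically defined translations, as in Weil's theorem on group chunks. Let $\mathcal O$ be the algebra of finite sums of operators $e_x\mapsto f(x)e_{x+a}$, where two functions $f$ are identified if they agree for generic $x$. For $a\in\Sigma^\circ$ the operator
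\[
 \rho_a:\ e_x\mapsto r(a,x)\,e_{x+a}
\]
is an invertible element of $\mathcal O$. By \eqref{eq:cocycle},
\[
 \rho_a\rho_b=r(a,b)\rho_{a+b}=\rho_b\rho_a
\]
whenever $r(a,b)$ is defined.

For arbitrary $a,b\in\Sigma^\circ$ write $b=b'+b''$ with $b'$ generic. Then $r(a,b')$, $r(a,b'')$ and $r(b',b'')$ are defined, so $\rho_a$ commutes with $\rho_b$. Hence the $\rho_a$ and the non-zero scalars generate an abelian group. Since $\CC^\times$ is divisible, this group has a character $\psi$ that is the identity on scalars. After replacing $e_a$ by $e_a/\psi(\rho_a)$, we have $r=1$ wherever $r$ is defined.

\smallskip
\emph{Step 3: the isomorphism.} The adjoint actions define graded homomorphisms from $L$ and from $\fs(s,\theta)$ to $\mathcal O$. They are non-zero, hence injective. By Step 2 they agree on the elements $e_a$, $a\in\Sigma^\circ$.

These elements generate each of the two algebras. Indeed, their span is normalized by the components with degrees in $Q$, so they generate a graded ideal. The two images therefore coincide, and $L\cong\fs(s,\theta)$.
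\end{proof}

\section{The case $L_0\ne0$}\label{sec:6}

Recall from \cite{N,ABFP2} that a \emph{Lie torus} is a Lie algebra $\bigoplus L^\alpha_a$, graded by the root lattice of a finite irreducible root system (possibly non-reduced) and by a second lattice, with the following properties.
\begin{itemize}
\item The non-zero $\alpha$ that occur are roots, and their components generate the algebra.
\item Each non-zero $L^\alpha_a$ with $\alpha\ne0$ is one-dimensional. Together with $L^{-\alpha}_{-a}$ it generates an $\fsl_2$ whose Cartan element acts as the coroot $\alpha^\vee$.
\item $L^\alpha_0\ne0$ for every indivisible root $\alpha$, and the degrees $a$ that occur generate the second lattice.
\end{itemize}
We use the following known result. A centreless Lie torus is either finitely generated over its centroid, or isomorphic to $\fsl_N(\CC_q)$, $N\ge2$, with its standard gradings \cite{N,BGK,BGKN,Y}. In the first case it is a multiloop algebra \cite{ABFP2}.

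\begin{proof}[Proof of Theorem~\ref{th:all}]
By Theorem~\ref{th:main} we may assume that $L_0\ne0$. The algebra $L_0$ is the complexification of a compact Lie algebra. Let $\ft$ be a $*$-invariant Cartan subalgebra of $L_0$, and decompose $L=\bigoplus L^\alpha_a$ into weight spaces. The weights span $\ft^*$, since the centre of $L$ is zero.

Let $\alpha\ne0$, and let $y\in L^\alpha_a$ be a unit vector. Then $[y,y^*]$ is the element of $\ft$ that represents $\alpha$, so $y$ and $y^*$ generate an $\fsl_2$. By $(\star)$ it acts locally finitely on $L$. Hence the non-zero weights are invariant under their reflections and have integer Cartan numbers. They lie in a finite-dimensional Euclidean space, so they form a finite root system.

If $z\in L^\alpha_a$ is orthogonal to $y$, then $[y^*,z]$ lies in $\ft$ and is orthogonal to $\ft$. So $z$ is a lowest weight vector of positive weight, and $z=0$. Thus $\dim L^\alpha_a=1$. Graded simplicity implies that the root system is irreducible and that the root spaces generate $L$.

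For each simple root choose a degree in which it occurs. Shift the grading by the resulting homomorphism from the root lattice to $\Lambda$, and replace $\Lambda$ by the subgroup generated by the new support. Using the Weyl group, we see that every indivisible root now occurs in degree zero. So $L$ is a centreless Lie torus. Hence it is a multiloop algebra or $\fsl_N(\CC_q)$.

In the second case it remains to prove that $|q(a,b)|=1$. Rescale the form and the basis $X_a$ so that $y_a=E_{12}X_a$ is a unit vector with $y_a^*=E_{21}X_a^{-1}$. The $y_a$ commute with each other, so $\|[y_a,y_b^*]\|^2=2$ for all $a,b$. Let $z=[[y_a,y_0^*],y_b]$, which is a multiple of $y_{a+b}$. Then
\[
 \|z\|^2=\ip{[[y_0,y_a^*],z]}{y_b}=2+q(a,b)+q(a,b)^{-1},
\]
while
\[
 \|z\|=\bigl|\ip{[y_a,y_0^*]}{[y_{a+b},y_b^*]}\bigr|\le2 .
\]
Thus $q(a,b)+q(a,b)^{-1}\in[-2,2]$, as required.

Conversely, a finite group of automorphisms of a simple Lie algebra $\mathfrak g$ preserves a compact real form. So a multiloop algebra is of compact type, with $t_i^*=t_i^{-1}$. For $\fsl_N(\CC_q)$ with $|q|=1$ use the trace form and $X_a^*=X_a^{-1}$, with a suitable normalization of the $X_a$. The algebras $\fs(s,\theta)$ were treated in the Introduction. Finally, a multiloop algebra with $r\ge1$ is not simple, which gives the last assertion.
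\end{proof}

\begin{remark}
In Theorem~\ref{th:main} the alternative is decided by locality. By Proposition~\ref{prop:finite}, a direction with bounded Cartan kernel and finite $\Gamma$ is a loop direction, as for the twisted current algebras of \cite[Example 3.1]{GK}. By Proposition~\ref{prop:infinite}, an infinite $\Gamma$ acts by translations on a root system of type $A_\infty$, as for the $\ZZ$-conformal algebra $gc_1(\ZZ)$ of \cite[Example 3.2]{GK}. The Poisson algebras correspond to double poles, and the hyperbolic sin algebras to poles off the unit circle.
\end{remark}

\begin{thebibliography}{ABFP2}

\bibitem[ABFP1]{ABFP1} B. Allison, S. Berman, J. Faulkner, A. Pianzola, Realization of graded-simple algebras as loop algebras, Forum Math. 20 (2008), 395--432.

\bibitem[ABFP2]{ABFP2} B. Allison, S. Berman, J. Faulkner, A. Pianzola, Multiloop realization of extended affine Lie algebras and Lie tori, Trans. Amer. Math. Soc. 361 (2009), 4807--4842.

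\bibitem[BGK]{BGK} S. Berman, Y. Gao, Y. Krylyuk, Quantum tori and the structure of elliptic quasi-simple Lie algebras, J. Funct. Anal. 135 (1996), 339--389.

\bibitem[BGKN]{BGKN} S. Berman, Y. Gao, Y. Krylyuk, E. Neher, The alternative torus and the structure of elliptic quasi-simple Lie algebras of type $A_2$, Trans. Amer. Math. Soc. 347 (1995), 4315--4363.

\bibitem[FFZ]{FFZ} D. Fairlie, P. Fletcher, C. Zachos, Trigonometric structure constants for new infinite-dimensional algebras, Phys. Lett. B 218 (1989), 203--206.

\bibitem[F]{F} P. Fletcher, The uniqueness of the Moyal algebra, Phys. Lett. B 248 (1990), 323--328.

\bibitem[GK]{GK} M. Golenishcheva-Kutuzova, V. Kac, $\Gamma$-conformal algebras, J. Math. Phys. 39 (1998), 2290--2305; arXiv:q-alg/9709006.

\bibitem[HLL]{HLL} G. Han, Y. Liu, K. Lu, Multiplicity-free gradings on semisimple Lie and Jordan algebras and skew root systems, Algebra Colloq. 26 (2019).

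\bibitem[HT]{HT} R. H{\o}egh-Krohn, B. Torr\'esani, Classification and construction of quasisimple Lie algebras, J. Funct. Anal. 89 (1990), 106--136.

\bibitem[IM]{IM} K. Iohara, O. Mathieu, Classification of simple Lie algebras on a lattice, Proc. London Math. Soc. 106 (2013), 508--564.

\bibitem[LN]{LN} O. Loos, E. Neher, Locally finite root systems, Mem. Amer. Math. Soc. 171 (2004), no.~811.

\bibitem[M]{M} O. Mathieu, Classification of simple graded Lie algebras of finite growth, Invent. Math. 108 (1992), 455--519.

\bibitem[N]{N} E. Neher, Lie tori, C. R. Math. Acad. Sci. Soc. R. Can. 26 (2004), 84--89.

\bibitem[OPT]{OPT} D. Olesen, G. Pedersen, M. Takesaki, Ergodic actions of compact abelian groups, J. Operator Theory 3 (1980), 237--269.

\bibitem[SV]{SV} M. Saveliev, A. Vershik, Continuum analogues of contragredient Lie algebras, Comm. Math. Phys. 126 (1989), 367--378.

\bibitem[S]{S} O. Schiffmann, Drinfeld realization of the elliptic Hall algebra, J. Algebraic Combin. 35 (2012), 237--262.

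\bibitem[Y]{Y} Y. Yoshii, Coordinate algebras of extended affine Lie algebras of type $A_1$, J. Algebra 234 (2000), 128--168.

\end{thebibliography}

\end{document}
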